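\documentclass{amsart}

\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\sh}[1]{\medskip \noindent {\bf #1}}
\newcommand{\field}{{\bf k}}
\DeclareMathOperator{\lk}{link}

\begin{document}
\title[A Short Proof of Browder's Theorem]{A Short Proof of Browder's Theorem on Face Numbers of Cohen-Macaulay Complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short, self-contained proof of a theorem of Browder: a full-dimensional Cohen-Macaulay subcomplex of a join of triangle-free graphs, each within one edge of being bipartite, has the $f$-vector of a balanced Cohen-Macaulay complex. A second short argument, which uses the Frankl-F\"uredi-Kalai theorem, allows any flag complex in place of the join. This proves Kalai's conjecture on the $f$-vectors of Cohen-Macaulay flag complexes.
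\end{abstract}

\maketitle

\section{Introduction}
\subsection{Background}
The $f$-vector of a simplicial complex records how many faces it has of each dimension. A flag complex may need many more colors than its dimension suggests, but Frohmader \cite{Fro} proved that its $f$-vector is always that of a balanced complex. Kalai predicted that the Cohen-Macaulay property can be kept as well (see \cite[p.~100]{StBook} and \cite{Bro}).

\begin{conjecture}\label{kalai}
Every Cohen-Macaulay flag complex shares its $f$-vector with a balanced Cohen-Macaulay complex.
\end{conjecture}

Caviglia, Constantinescu and Varbaro \cite{CCV}, extending \cite{CV}, found a balanced Cohen-Macaulay complex with the same nonzero $h$-numbers. Its dimension may differ, and so may its $f$-vector. Chong and Nevo \cite{CN} strengthened Frohmader's theorem to take top homology into account. Our main subject is the following result of Browder, which gives the conclusion of the conjecture for complexes that are nearly balanced.

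\begin{theorem}[{\cite[Theorem 1.2]{Bro}}]\label{main}
Let $\Gamma=\Gamma_1*\cdots*\Gamma_k$, where each factor is a triangle-free graph, viewed as a complex of dimension $0$ or $1$, that can be made bipartite by deleting at most one edge. If $\Delta\subseteq\Gamma$ is Cohen-Macaulay and $\dim\Delta=\dim\Gamma$, then some balanced Cohen-Macaulay complex of that dimension has the same $f$-vector as $\Delta$.
\end{theorem}

The statement printed in \cite{Bro} asks only for a balanced complex, while the abstract and the proof there supply a Cohen-Macaulay one. We prove the stronger form. The printed form turns out to need no algebra at all (Remark \ref{compression}).

The only earlier proof we know is Browder's. It passes to a field of rational functions, builds an automorphism of the polynomial ring from block matrices, checks the Kind-Kleinschmidt rank condition, computes a reverse lexicographic initial ideal, and then carries these data through joins and subcomplexes. The proof in Section \ref{proof} needs none of these steps. It writes down one or two linear equations for each factor and multiplies them by a variable.

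In Section \ref{flag} we give an independent argument which makes no use of the factors. It relies on the Frankl-F\"uredi-Kalai theorem, and in return it proves more.

\begin{theorem}\label{general}
The conclusion of Theorem \ref{main} holds for every flag complex $\Gamma$ and every Cohen-Macaulay subcomplex $\Delta\subseteq\Gamma$ with $\dim\Delta=\dim\Gamma$.
\end{theorem}

The case $\Delta=\Gamma$ is Conjecture \ref{kalai}, of which we know no earlier proof.

\subsection{Preliminaries}
We fix notation and recall a few standard facts, for which see \cite[Chapters II and III]{StBook}.

\sh{Face Numbers and Colorings.}
The \emph{size} of a face is its number of vertices, and $f_{i-1}(\Delta)$ counts the faces of $\Delta$ of size $i$. If $\dim\Delta=d-1$, the identity
\[
\sum_i h_i(\Delta)t^i=\sum_{i=0}^d f_{i-1}(\Delta)t^i(1-t)^{d-i}
\]
defines the $h$-vector. For fixed $d$, each of the two vectors determines the other. A complex is \emph{$d$-colorable} if its vertices can be given at most $d$ colors so that no face repeats a color, and a $d$-colorable complex of dimension $d-1$ is \emph{balanced}. A complex is \emph{flag} if every set of pairwise adjacent vertices is a face. The \emph{join} $\Gamma_1*\Gamma_2$ of complexes on disjoint vertex sets consists of the unions $F_1\cup F_2$ with $F_i\in\Gamma_i$.

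\sh{Stanley-Reisner Rings.}
Let $\field$ be an infinite field of any characteristic. If the faces of $\Delta$ are subsets of $V$, then $\field[\Delta]$ is the quotient of $\field[x_v:v\in V]$ by the products $\prod_{v\in F}x_v$ with $F\notin\Delta$. In particular $x_v=0$ if $\Delta$ does not use $v$. We need one property of Cohen-Macaulay (CM) complexes over $\field$, the one taken as the definition in \cite{Bro}. If $\Delta$ is CM of dimension $d-1$ and $R$ is a quotient of $\field[\Delta]$ by $d$ linear forms, then
\begin{equation}\label{cm}
\dim_\field R<\infty\quad\Longrightarrow\quad \dim_\field R_i=h_i(\Delta)\ \text{ for all } i.
\end{equation}

\sh{Balanced Complexes.}
A \emph{shelling} of a pure complex is an ordering of its facets such that each facet has a unique minimal subset lying in no earlier facet, called its \emph{restriction}. A complex with a shelling is CM over every field, and its $h_i$ is the number of restrictions of size $i$.

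The next lemma is due to Bj\"orner, Frankl and Stanley \cite{BFS}. We include a proof, using a construction that can be found in \cite{BV} and \cite{Fro2}.

\begin{lemma}\label{bfs}
For every nonempty $d$-colorable complex $\Sigma$ there is a balanced CM complex of dimension $d-1$ with $h_i=f_{i-1}(\Sigma)$ for all $i$.
\end{lemma}

\begin{proof}
Take one new vertex of each of the $d$ colors. For $F\in\Sigma$, let $\widehat F$ be $F$ together with the new vertices of the colors missing from $F$. The sets $\widehat F$ are the facets of a balanced complex of dimension $d-1$. List them by weakly increasing $|F|$. No facet before $\widehat F$ contains $F$, whereas a subset of $\widehat F$ that misses some $v\in F$ lies in the earlier facet $\widehat{F\setminus v}$. So the list is a shelling, and the restriction of $\widehat F$ is $F$.
\end{proof}

\section{Proof of the Main Theorem}\label{proof}

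\subsection{Outline}
Stanley \cite{St79} treated a balanced CM complex by setting the sum of the variables of each color equal to zero. The quotient has a monomial basis which is a colored complex. A non-bipartite factor of $\Gamma$ needs three colors but has room for only two equations, so we set its three color sums equal to one another. The resulting basis is still colored with the right number of colors.

Browder also follows Stanley's plan, adapting \cite{Nov} and \cite{BN}. The sets $A$ and $B$ below and the use of triangle-freeness come from \cite{Bro}, and the matrices there encode our equations up to signs and relabeling. The saving comes from computing in the quotient ring, for all factors at once. Two identities there give both the coloring and the finite-dimensionality required in \eqref{cm}.

\subsection{Proof of Theorem \ref{main}}
Let $\dim\Gamma=d-1$. A bipartite factor of dimension $1$ is contained in the join of its two color classes, and replacing it by that join does not change $d$. So we may assume that each factor is either $0$-dimensional or not bipartite.

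\sh{The Equations.}
If $\Gamma_i$ is not bipartite, let $\{y,z\}$ be an edge whose deletion makes it so. Then $y$ and $z$ lie in the same class. Write the two classes as $A\sqcup\{y,z\}$ and $B$, and impose the two equations
\begin{equation}\label{two}
x_y\;=\;x_z+\sum_{a\in A}x_a\;=\;\sum_{b\in B}x_b.
\end{equation}
If $\Gamma_i$ is $0$-dimensional, write its vertex set as $A\sqcup\{z\}$ and impose
\begin{equation}\label{one}
0\;=\;x_z+\sum_{a\in A}x_a.
\end{equation}
Altogether we have $d$ linear equations and $d$ disjoint sets $A$ or $B$, which we call \emph{blocks}. Let $R$ be the quotient of $\field[\Delta]$ by these equations. They can be solved for every $x_y$ and $x_z$, so the variables in the blocks generate $R$.

\sh{Products Within a Block.}
No block contains an edge, so two distinct variables from one block have product $0$ in $R$. A vertex $a\in A$ is also not adjacent to $y$ or $z$. Multiplying \eqref{one}, or the first equation of \eqref{two}, by $x_a$ therefore gives
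\[
x_a^2=0.
\]
For $b\in B$, multiplying \eqref{two} by $x_b$ gives
\[
x_bx_y\;=\;x_bx_z+\sum_{a\in A}x_ax_b\;=\;x_b^2.
\]
Since $b,y,z$ do not form a triangle, $x_bx_y=0$ or $x_bx_z=0$. Hence $x_b^2$ equals either $0$ or $\sum_{a\in A}x_ax_b$.

\sh{The Basis.}
Order the block variables so that all those from sets $A$ are smaller than all those from sets $B$, and order the monomials of each degree in these variables lexicographically. Call such a monomial \emph{standard} if, in $R$, it is not in the span of the smaller monomials of its degree. The standard monomials form a basis of $R$. Multiplication by a monomial preserves the order, so every divisor of a standard monomial is standard.

Because $x_ax_b<x_b^2$, we have just shown that no product of two variables from one block, equal or distinct, is standard. Thus the standard monomials are squarefree, and their supports form a simplicial complex $\Sigma$ which is properly colored by the $d$ blocks. In particular $R$ is finite-dimensional, and \eqref{cm} gives $f_{i-1}(\Sigma)=h_i(\Delta)$ for all $i$. Lemma \ref{bfs} now provides a balanced CM complex with the dimension and $h$-vector of $\Delta$, and hence with its $f$-vector. \qed

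\begin{example}
Let $\Delta=\Gamma$ be the pentagon with vertices $y,z,b',a,b$ in cyclic order, so that $A=\{a\}$ and $B=\{b,b'\}$. In $R$ we have $x_a^2=x_{b'}^2=x_bx_{b'}=0$ and $x_b^2=x_ax_b=-x_ax_{b'}$. For $x_a<x_b<x_{b'}$ the standard monomials are $1,x_a,x_b,x_{b'},x_ax_b$. Lemma \ref{bfs} turns them into a $4$-cycle with a pendant edge, which has five vertices and five edges.
\end{example}

\begin{remark}\label{compression}
If the balanced complex is not required to be CM, the compression of Erd\H{o}s, Ko and Rado \cite{EKR} is enough, and $\Delta$ need not be CM either. For a non-bipartite factor $\Gamma_i$ with $y,z$ as above, replace each face $F$ with $z\in F$ and $y\notin F$ by $(F\setminus z)\cup y$, unless that set is already a face. This operation takes complexes to complexes and preserves $f$-vectors and inclusions. Applied to $\Gamma$, it changes only $\Gamma_i$, where by triangle-freeness it moves every edge $\{z,b\}$ with $b\in B$ to $\{y,b\}$. The new factor is bipartite, with classes $A\cup y$ and $B\cup z$. After doing this for each such factor, $\Gamma$ has become $d$-colorable, and so has $\Delta$.

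Compression can destroy the CM property. It turns the path $z,b',a,b,y$ in the pentagon into a $4$-cycle and an isolated vertex.
\end{remark}

\section{Subcomplexes of Arbitrary Flag Complexes}\label{flag}

Frohmader \cite{Fro} proves his theorem by choosing a vertex with the largest link and deleting its non-neighbors one at a time. We run the same induction on finite-dimensional quotients of $\field[\Gamma]$, with a chain of ideals in place of the deletions. The choice of vertex and the coning construction below are his. A related use of filtrations by linear forms appears in \cite{Abe}.

Call a sequence $c=(c_0,c_1,\ldots)$ \emph{$d$-colorable} if some finite $d$-colorable complex has exactly $c_j$ faces of size $j$ for every $j$. We allow the complex with no faces, so the zero sequence qualifies. A finite set of positive integers is \emph{$d$-permissible} if its elements are distinct modulo $d$; for $d=0$ we let only the empty set be permissible. Among sets of equal size, $F$ precedes $G$ if the largest element of their symmetric difference is in $G$.

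\begin{theorem}[Frankl, F\"uredi and Kalai \cite{FFK}]\label{ffk}
Let $c$ be a sequence of nonnegative integers, only finitely many of them nonzero.
\begin{enumerate}
\item If $c$ is $d$-colorable, then the first $c_j$ $d$-permissible sets of size $j$, taken for all $j$, form a simplicial complex $\Sigma_d(c)$.
\item Suppose that $c_0=1$ and that, for each $j\geq1$, some $d$-colorable complex has exactly $c_j$ faces of size $j$ and $c_{j+1}$ faces of size $j+1$. Then $c$ is $d$-colorable.
\end{enumerate}
\end{theorem}

Part (2) holds because each inequality in the numerical characterization of \cite{FFK} involves just two consecutive entries; see also \cite[Section 3]{Fro}. For a graded algebra $R$, write $H_t(R)=\dim_\field R_t$ and $H(R)=(H_0(R),H_1(R),\ldots)$.

\begin{proposition}\label{quotients}
Let $\Gamma$ be a flag complex, and let $\theta_1,\ldots,\theta_d$ be linear forms such that $\field[\Gamma]/(\theta_1,\ldots,\theta_d)$ is finite-dimensional. Then $H(R)$ is $d$-colorable for every graded quotient $R$ of this algebra.
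\end{proposition}

\begin{proof}
We use induction on $d$. The claim is trivial if $R=0$ or if $\Gamma$ has no vertices, so assume otherwise. For each vertex $v$, the infinite-dimensional algebra $\field[x_v]$ is a quotient of $\field[\Gamma]$, so $x_v$ occurs in some $\theta_s$. In particular $d\geq1$.

Let $W_v$ be the set of vertices other than $v$ that are not adjacent to $v$, and put $R^v=R/(x_w:w\in W_v)$. Since $\Gamma$ is flag, so is $\lk(v)=\{F:v\notin F,\ F\cup v\in\Gamma\}$, and
\[
\field[\Gamma]/(x_w:w\in W_v)=\field[\lk(v)][x_v].
\]
Use $\theta_s$ to eliminate $x_v$. This shows that the quotient of the displayed ring by $\theta_1,\ldots,\theta_d$, which is finite-dimensional and maps onto $R^v$, is a quotient of $\field[\lk(v)]$ by $d-1$ linear forms. By induction, $H(Q)$ is $(d-1)$-colorable for every vertex $v$ and every graded quotient $Q$ of $R^v$.

Now fix $j\geq1$, and choose $v$ so that $H_j(R^v)$ is as large as possible. Write $W_v=\{w_1,\ldots,w_m\}$, and let $J_i$ be the ideal $(x_{w_1},\ldots,x_{w_i})$ of $R$, with $J_0=0$. The module $J_i/J_{i-1}$ is generated by $x_{w_i}$, which is annihilated by $x_w$ for all $w\in W_{w_i}$. It is therefore isomorphic to a graded quotient $Q_i$ of $R^{w_i}$, with degrees raised by one. As $R/J_m=R^v$, we obtain
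\begin{equation}\label{sum}
H_t(R)=H_t(R^v)+\sum_{i=1}^m H_{t-1}(Q_i)\qquad(t\geq1),
\end{equation}
and the choice of $v$ gives
\begin{equation}\label{max}
H_j(Q_i)\leq H_j(R^{w_i})\leq H_j(R^v).
\end{equation}

Using Theorem \ref{ffk}(1), let $\Omega_0=\Sigma_{d-1}(H(R^v))$, and for $1\leq i\leq m$ let $\Omega_i$ consist of the faces of size at most $j$ in $\Sigma_{d-1}(H(Q_i))$. All of these complexes are colored by the residues modulo $d-1$. Take new vertices $u_1,\ldots,u_m$ of a $d$th color, and form the $d$-colorable complex
\[
\Omega=\Omega_0\cup\bigcup_{i=1}^m\{F,\ F\cup u_i: F\in\Omega_i\}.
\]
For $i\geq 1$, the complex $\Omega_i$ has no faces of size $j+1$, and by \eqref{max} its faces of size $j$ already belong to $\Omega_0$. So for $t=j$ and $t=j+1$, the number of faces of $\Omega$ of size $t$ is the right side of \eqref{sum}, that is, $H_t(R)$. Since $j$ was arbitrary, Theorem \ref{ffk}(2) shows that $H(R)$ is $d$-colorable.
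\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Let $\dim\Gamma=d-1$. The ring $\field[\Gamma]$ has Krull dimension $d$ and $\field$ is infinite, so there are linear forms $\theta_1,\ldots,\theta_d$ with $\field[\Gamma]/(\theta_1,\ldots,\theta_d)$ finite-dimensional. The algebra $R=\field[\Delta]/(\theta_1,\ldots,\theta_d)$ is a graded quotient of this one. Hence $H(R)$ is $d$-colorable by Proposition \ref{quotients}, and it equals $h(\Delta)$ by \eqref{cm}. Lemma \ref{bfs} completes the proof.
\end{proof}

\end{document}
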